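\documentclass{amsart}
\usepackage{amssymb}
\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\rank{rank}
\DeclareMathOperator\ran{ran}
\DeclareMathOperator\spec{spec}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\R}{\mathbb{R}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Universality for sums of dependent rank one matrices]
{Bulk Universality for the Sum of Dependent Matrices of Rank One}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $n\times n$ matrices $M_n=\sum_{\alpha=1}^m\tau_\alpha\,y_\alpha\otimes y_\alpha$, $m/n\to c>0$, with no independence between the vectors $y_\alpha$ or between their components. Let the array $(y_1,\dots,y_m)$ have an arbitrary isotropic log-concave distribution in $\R^{nm}$, for instance the uniform distribution on an isotropic convex body. Let the weights $\tau_\alpha$ be independent of it and of each other, for instance uniform on an arbitrarily short interval around $1$. We prove that the ratios of consecutive eigenvalue gaps of $M_n$ have the same limiting distribution as for the Gaussian Orthogonal Ensemble. Apart from mild bounds on its size, the array is only required to have a density bounded by $e^{O(n^2)}$. The same result holds for a symmetric matrix with such a density plus an independent random diagonal. The proof uses no local law for $M_n$, whose spectrum need not even have a limiting distribution.
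\end{abstract}

\maketitle

\section{Introduction: Problem and Main Results}

Let $y_1,\dots,y_m$ be random vectors of $\R^n$ and let $Y$ be the $n\times m$ matrix with these columns. Given real weights $\tau_\alpha$ and a real symmetric matrix $A$, put
\begin{equation}\label{M}
M_n=A+\sum_{\alpha=1}^m\tau_\alpha\,y_\alpha\otimes y_\alpha,
\qquad n\to\infty,\quad m/n\to c\in(0,\infty).
\end{equation}
We are mainly interested in $A=0$. We write $(\;,\;)$ and $|\cdot|$ for the Euclidean scalar product and norm. The operator, Hilbert--Schmidt and trace norms of a matrix are $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$.

Marchenko and Pastur \cite{MP} introduced the ensemble (\ref{M}), with i.i.d.\ vectors and i.i.d.\ weights, and found its limiting eigenvalue distribution. Later work showed that log-concavity of the vectors can take the place of independence of their components. Pajor and Pastur \cite{PP} proved this for the limiting distribution. Gu\'edon, Lytova, Pajor and Pastur \cite{GLPP}, whose paper is our starting point, proved the Central Limit Theorem for linear eigenvalue statistics for a class of unconditional vectors. Local laws and the Tracy--Widom law for log-concave vectors were obtained in \cite{BX,FMPW,CL}. In all these papers the $m$ vectors are independent.

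From the point of view of convex geometry, the natural assumption is that the whole matrix $Y$ is an isotropic log-concave point of $\R^{nm}$. Little is known in this generality; see \cite{AC} for the circular law under unconditionality and \cite{FLM} for the smallest singular value. In fact the results of \cite{PP,GLPP} fail here. If $Y$ is uniform on a ball of the operator norm and $m=n$, the limiting eigenvalue distribution of $YY^T$ is an arcsine law. If $Y$ is uniform on a Euclidean ball, the fluctuations of $\Tr YY^T$ are asymptotically exponential. Our goal is to show that the \emph{local} eigenvalue statistics nevertheless remain universal, for every convex body and for typical weights.

Bulk universality is known for matrices with independent entries (see \cite{PY} and its references), for entries with decaying correlations \cite{EKS}, for invariant ensembles \cite{PS,BEY}, and for sums of matrices in Haar distributed relative position \cite{CheL}. These proofs, and the approach through loop equations in \cite{BH}, start from explicit formulas or from a local law. Neither is available in our setting. We use only the following properties.

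\begin{definition}\label{d:diffuse}
A random $n\times m$ matrix $Y$ is \emph{diffuse} if, with $C_0$ independent of $n$,
\begin{itemize}
\item[(i)] $\sqrt n\,Y$ has a density bounded by $e^{C_0n^2}$;
\item[(ii)] $\E\|Y\|_2^2\le C_0n$;
\item[(iii)] $\PP\{\|Y\|^2>n^{1/1000}\}\to0$.
\end{itemize}
A random symmetric matrix is \emph{diffuse} if it satisfies (i), on the space of symmetric matrices, and (ii).
\end{definition}

Every isotropic log-concave matrix is diffuse (Lemma \ref{l:lc}). We consider two cases:
\begin{itemize}
\item[(I)] $A=0$ and $Y$ is diffuse;
\item[(II)] $A$ is diffuse, $m=n$ and $Y$ is the identity, so $M_n=A+\mathrm{diag}(\tau_\alpha)$.
\end{itemize}
Throughout the paper the weights have the form
\begin{equation}\label{tau}
\tau_\alpha=\bar\tau_\alpha+\varepsilon_n\xi_\alpha\in[C_0^{-1},C_0],
\qquad n^{-1/2}\log n\le\varepsilon_n\le1 .
\end{equation}
Here the $\bar\tau_\alpha$ are non-random and may depend on $n$. The $\xi_\alpha$ are i.i.d., independent of $(A,Y)$, and have a fixed density which is bounded, compactly supported and continuous almost everywhere.

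Let $I$ be a compact interval of positive length, contained in $(0,\infty)$ in case (I). Let $E$ be uniform on $I$ and independent of everything else. Put $L=n^{9/20}$, and let $P_E$ be the spectral projection of $M_n$ for $[E-L/n,E+L/n]$. A variation of the weights changes $P_EM_nP_E$ by a linear combination of the matrices $P_Ey_\alpha\otimes P_Ey_\alpha$. The next definition describes the directions which such combinations miss.

\begin{definition}\label{d:flex}
A unit vector $q\in\R^n$ is \emph{$(\delta,\zeta)$-rigid at $E$} if there is a symmetric matrix $B=P_EBP_E$ such that $\|B\|_2\le1$, $|(Bq,q)|\ge\delta$, and
\[
n|(By_\alpha,y_\alpha)|\le\zeta\quad\text{for all but at most $m/10$ values of $\alpha$.}
\]
Let $r_{\delta,\zeta}(E)$ be the largest size of an orthonormal system of such vectors. We call $M_n$ \emph{flexible on $I$} if for all $\delta,\theta\in(0,1)$ there is $\zeta>0$ with
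\[
\limsup_{n\to\infty}\PP\{r_{\delta,\zeta}(E)\ge\theta L\}\le\theta .
\]
\end{definition}

Flexibility is a form of eigenvector delocalization. It says that the coordinates of neighbouring eigenvectors satisfy few approximate quadratic relations.

\begin{lemma}\label{l:flex}
In cases {\rm(I)} and {\rm(II)} the matrix $M_n$ is flexible on $I$.
\end{lemma}

Let $W_d$ be a $d\times d$ matrix of the Gaussian Orthogonal Ensemble (GOE) with off-diagonal variance $1/d$. Let $\Xi$ be the $\mathrm{Sine}_1$ process, the limit in law of $\spec(dW_d/\pi)$. It is simple, stationary and ergodic, has intensity one, and is determined by its correlation functions. For $\rho>0$ let $\Xi_\rho=\rho^{-1}\Xi$ be its dilate of intensity $\rho$, and put $\Xi_0=\emptyset$.

\begin{theorem}\label{t:local}
Let $(A,Y)$ be any pair, random or not, such that $Y$ satisfies condition {\rm(iii)} of Definition \ref{d:diffuse}. Assume (\ref{tau}) and let $M_n$ be flexible on $I$. Then the point processes
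\[
\Xi^{(n)}=\spec\big(n(M_n-E)\big)
\]
are tight in the vague topology. Every limit point has the law of $\Xi_\rho$ for some random $\rho\ge0$ independent of $\Xi$. In particular, this holds in cases {\rm(I)} and {\rm(II)}.
\end{theorem}

The intensity $\rho$ depends on the model, and Theorem \ref{t:local} allows it to vanish. To obtain a statement about almost all eigenvalues which has no free parameter, we pass to ratios of gaps. Let $\varphi$ be a bounded continuous function on $(0,\infty)^k$ which is homogeneous of degree zero. By ergodicity the limit
\[
\langle\varphi\rangle_{\rm GOE}=\lim_{s\to\infty}\frac1s\sum_{0<x_i<s}
\varphi(x_{i+1}-x_i,\dots,x_{i+k}-x_{i+k-1}),
\]
where $x_i$ are the ordered points of $\Xi$, exists and is non-random. Our main result is the following.

\begin{theorem}\label{t:main}
Assume {\rm(I)} or {\rm(II)}, and (\ref{tau}) with $\varepsilon_n=\varepsilon>0$ fixed. Let $\lambda_1<\dots<\lambda_p$, $p=\min(m,n)$, be the non-zero eigenvalues of $M_n$. Then for every $k$ and every $\varphi$ as above we have in probability
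\begin{equation}\label{main}
\lim_{n\to\infty}\frac1p\sum_{i=1}^{p-k}
\varphi(\lambda_{i+1}-\lambda_i,\dots,\lambda_{i+k}-\lambda_{i+k-1})
=\langle\varphi\rangle_{\rm GOE}.
\end{equation}
In particular, (\ref{main}) holds for $\sum_\alpha\tau_\alpha y_\alpha\otimes y_\alpha$ whenever $\sqrt n\,(y_1,\dots,y_m)$ is a log-concave vector of $\R^{nm}$ with mean zero and identity covariance.
\end{theorem}

\begin{remark}
By Fubini's theorem, for each sequence of isotropic convex bodies (\ref{main}) holds for all non-random weights in $[1-\varepsilon,1+\varepsilon]^m$, $\varepsilon<1$, outside a set of vanishing relative volume. In this respect the theorem resembles the central limit theorem for convex sets \cite{K07}, which holds for every body and for most directions. A diagonal argument allows $\varepsilon$ to tend to zero slowly.
\end{remark}

\begin{remark}
A Gaussian matrix of bounded norm, conditioned on \emph{any} event of probability at least $e^{-Cn^2}$, is diffuse. Hence (\ref{main}) holds, to any given accuracy, for all non-random $Y$ of bounded norm outside a set whose Gaussian measure is eventually below $e^{-Cn^2}$ for every $C$.
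\end{remark}

\begin{remark}
For diffuse matrices the randomness of the weights cannot be dropped. A symmetric matrix with Haar distributed eigenvectors and independent eigenvalues, uniform on $[i/n,i/n+n^{-2}]$, is diffuse, and all its gap ratios tend to one. We do not know whether (\ref{main}) holds for every isotropic log-concave $Y$ with all $\tau_\alpha$ exactly equal to $1$. We also make no claim at a fixed energy.
\end{remark}

To prove Theorem \ref{t:local} we extract from the weights a GOE matrix of large but bounded size which acts on the eigenvectors near $E$. We then apply to this block the theorem of Landon, Sosoe and Yau \cite{LSY}. The closest earlier arguments known to us concern random regular graphs. Backhausz and Szegedy \cite{BS} used entropy to show that their eigenvectors are Gaussian. The preprint \cite{OA1} combines this idea with a local law to insert Gaussian noise into the local spectrum, and it also concludes by \cite{LSY}; diagonal disorder on these graphs is treated in \cite{OA2}. Our hypotheses allow the eigenvectors of a diffuse matrix to be far from Gaussian, and we use entropy only to obtain flexibility.

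Section \ref{s:lc} collects the facts we need on log-concave and diffuse matrices. Lemma \ref{l:flex} is proved in Section \ref{s:flex}, and the two theorems in Section \ref{s:main}. Three auxiliary lemmas are proved in Section \ref{s:aux}.

\section{Random matrices with log-concave distribution}\label{s:lc}

\begin{lemma}\label{l:lc}
Let $Y$ be a random rectangular or symmetric matrix. Suppose that $\sqrt n\,Y$ is a log-concave vector of the corresponding Euclidean space, with mean zero and identity covariance. Then $Y$ is diffuse.
\end{lemma}

\begin{proof}
Let $X=\sqrt n\,Y$ and let $d=O(n^2)$ be the dimension. Condition (ii) is clear. By the solution of the slicing problem \cite{KL}, the density of $X$ is at most $C^d$, which is (i).

Let $\Gamma$ be a standard Gaussian vector. By \cite[Theorem 1]{EL} and the estimate preceding it, every norm satisfies
\[
\E\|X\|\le C\Big(\log d\sum_{k\le d}\sigma_k^2/k\Big)^{1/2}\E\|\Gamma\|,
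\]
where $\sigma_k$ is the thin shell constant in dimension $k$. Since $\sigma_k^2\le C\log(k+1)$ by \cite{K23}, we obtain $\E\|Y\|\le C\log^{3/2}n$ for the operator norm. This gives (iii).
\end{proof}

Put $T=\mathrm{diag}(\tau_\alpha)$. Let $Z=\sqrt n\,YT^{1/2}$ in case (I) and $Z=\sqrt n\,M_n$ in case (II).

\begin{lemma}\label{l:transfer}
For every $\theta>0$ there is $\Lambda$ with the following property. If the sets $\mathcal B_n$ have standard Gaussian measure at most $e^{-\Lambda n^2}$, then $\PP\{Z\in\mathcal B_n\}\le\theta$ for large $n$.
\end{lemma}

\begin{proof}
By (\ref{tau}) and Definition \ref{d:diffuse}, $Z$ has a density bounded by $e^{Cn^2}$, and $\E\|Z\|_2^2\le Cn^2$. The ball $\|Z\|_2^2\le 2Cn^2/\theta$ has probability at least $1-\theta/2$. On this ball the density of $Z$ is at most $e^{C(\theta)n^2}$ times the Gaussian density. Take $\Lambda=C(\theta)+1$.
\end{proof}

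\begin{lemma}\label{l:tight}
In cases {\rm(I)} and {\rm(II)}, for every $\theta>0$ one can choose $I$ so that, for large $n$, the expected number of non-zero eigenvalues of $M_n$ outside $I$ is at most $\theta n$.
\end{lemma}

\begin{proof}
Eigenvalues of large modulus are controlled by $\E\|Z\|_2^2\le Cn^2$. It remains to treat the small eigenvalues in case (I). The $j$-th smallest singular value of a standard Gaussian $p\times p$ matrix is below $bj/\sqrt p$ with probability at most $(Cb)^{j^2}$ \cite{Sz}. Adding rows or columns can only increase the $p$ singular values. Take $j$ to be a small multiple of $n$, then take $b$ small, and apply Lemma \ref{l:transfer}.
\end{proof}

\section{Proof of Lemma \ref{l:flex}}\label{s:flex}

Call an $r$-tuple $B_1,\dots,B_r$ of symmetric matrices \emph{$\delta$-admissible} if $\|B_l\|_2\le1$ for all $l$ and there are vectors $q_1,\dots,q_r$ with
\begin{equation}\label{adm}
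\sum_lq_l\otimes q_l\le1,\qquad|(B_lq_l,q_l)|\ge\delta\quad(l=1,\dots,r).
\end{equation}
By Lemma \ref{l:ball}, a Gaussian vector is very unlikely to make all the corresponding quadratic forms small. We apply this to the rows of the matrix of eigenvectors.

Fix $\delta,\theta$ and put $r=\lceil\theta L\rceil$, $D=6/(\theta|I|)$. Since $\int_I\rank P_E\,dE\le2L$, we have $\PP\{\rank P_E>DL\}\le\theta/3$. Call an energy $E$ \emph{bad} if $\rank P_E\le DL$ and $r_{\delta,\zeta}(E)\ge r$. It suffices to find $\zeta$ such that, for large $n$,
\begin{equation}\label{bad}
\PP\big\{\text{the bad energies in $I$ have measure greater than }\theta|I|/3\big\}\le\theta/3 .
\end{equation}
On the event in (\ref{bad}) there are at least $\theta|I|n/(12L)$ bad energies with disjoint windows $[E-L/n,E+L/n]$. We keep $k=\lfloor c_1n/L\rfloor$ of them, where the constant $c_1>0$ is so small that also $kDL\le m/4$.

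In case (I) let $\psi_i$ be the eigenvectors of $M_n$ with non-zero eigenvalues $\lambda_i$, and let $V$ be the $m\times p$ matrix of right singular vectors of $Z$. Then
\[
(y_\alpha,\psi_i)=(\lambda_i/\tau_\alpha)^{1/2}V_{\alpha i}.
\]
In case (II) let $V$ be the matrix of eigenvectors $\psi_i$, so that $(y_\alpha,\psi_i)=V_{\alpha i}$. Each window corresponds to an interval $J$ of indices $i$, and we put $v_{\alpha,J}=\sqrt m\,(V_{\alpha i})_{i\in J}$.

Write a matrix $B$ from Definition \ref{d:flex} in the basis $(\psi_i)_{i\in J}$. In case (I) replace its entries $B_{ii'}$ by $B_{ii'}\sqrt{\lambda_i\lambda_{i'}}/\max_{j\in J}\lambda_j$. This changes $B$ by $o(1)$ in $\|\cdot\|_2$ and does not increase its norm. The images under $P_E$ of orthonormal vectors satisfy the first condition in (\ref{adm}). Hence the event in (\ref{bad}) implies the following event $\mathcal B$, which depends only on $V$:
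\begin{quote}
there are $k$ disjoint intervals $J$ of length at most $DL$, and for each of them a $\delta/2$-admissible tuple $(B_{J,l})_{l\le r}$ on $\R^J$, such that for every $J$ and $l$ the inequality $|(B_{J,l}v_{\alpha,J},v_{\alpha,J})|\le C\zeta$ fails for at most $m/10$ values of $\alpha$.
\end{quote}
By Lemma \ref{l:transfer} we may now take $Z$ standard Gaussian. We must show that for every $\Lambda$ there is $\zeta$ with $\PP\{\mathcal B\}\le e^{-\Lambda n^2}$ for large $n$. After a random choice of the signs of its columns, $V$ is Haar distributed.

There are at most $n^{2k}$ choices of the intervals. Since $|v_{\alpha,J}|^2\le m$, we may restrict the tuples to an $n^{-2}$-net in the set of admissible tuples, if we replace $C\zeta$ by $2C\zeta$. The total number of choices is
\[
\exp\big(O(krL^2\log n)\big)=\exp\big(O(n^{19/10}\log n)\big).
\]

Fix one choice. Consider the block $X$ of $V$ formed by the first $m_1=\lfloor m/2\rfloor$ rows and the $p_0\le m/4$ selected columns. It has the density \cite[Chapter 7]{Ea}
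\[
\pi^{-m_1p_0/2}\prod_{j=0}^{p_0-1}\frac{\Gamma((m-j)/2)}{\Gamma((m-m_1-j)/2)}\,
\det(1-X^TX)^{(m-m_1-p_0-1)/2},\qquad\|X\|\le1 .
\]
So the density of $\sqrt m\,X$ is at most $1$, while $\|\sqrt m\,X\|_2^2\le m^2$. At the cost of a factor $e^{Cn^2}$ we may therefore take the vectors $v_{\alpha,J}$, $\alpha\le m_1$, to be independent and standard Gaussian.

For a given $J$, at most $rm/10$ of the inequalities fail. Hence at least $m_1-m/5\ge m/4$ of the rows $\alpha\le m_1$ satisfy at least $r/2$ of their $r$ inequalities. A subtuple of an admissible tuple is admissible. By Lemma \ref{l:ball}, for any $\Lambda_1$ we can thus choose $\zeta$ so that a given row has this property with probability at most $2^re^{-\Lambda_1r/2}$. For large $\Lambda_1$ we conclude that
\[
\PP\{\mathcal B\}\le e^{Cn^2}\Big(2^m\big(2e^{-\Lambda_1/2}\big)^{rm/4}\Big)^k
\le e^{(C'-c_2\Lambda_1)n^2},
\]
where $C'$ and $c_2>0$ do not depend on $\Lambda_1$. This proves the lemma. \qed

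\section{Proofs of Theorems \ref{t:local} and \ref{t:main}}\label{s:main}

For an orthogonal projection $Q$ put $Q^\perp=1-Q$. Let $\mathcal S_Q$ be the space of real symmetric matrices $B=QBQ$ with the Hilbert--Schmidt scalar product. The resolvent $(H-z)^{-1}$ is denoted by $G(z)$, and it carries the same accents and indices as $H$.

The main step is the following proposition. It says that, near a typical energy, $nM_n$ is close to a matrix which contains an independent GOE block of any prescribed strength $K$.

\begin{proposition}\label{p:block}
Assume the hypotheses of Theorem \ref{t:local}. Let $K\ge1$ and $a,\gamma\in(0,1)$. For large $n$ one can define on one probability space symmetric matrices $H$ and $H_*$, a real random variable $w$, an orthogonal projection $Q$ and a matrix $\Gamma_Q\in\mathcal S_Q$ such that:
\begin{itemize}
\item[(i)] the total variation distance between the laws of $(H,w)$ and $(nM_n,nE)$ tends to zero;
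\item[(ii)] given $(H_*,Q)$, the variable $w$ has a density, and given $(H_*,Q,w)$, the matrix $\Gamma_Q$ is standard Gaussian in $\mathcal S_Q$;
\item[(iii)] $\E\rank Q\le Ca^{-8}K$;
\item[(iv)] $\PP\{\eta\|G(w+i\eta)Q^\perp\|_2^2>a^4\}\le Ca^2$ for each $\eta\in[1,K]$;
\item[(v)] for $H^\sharp=H_*+\sqrt K\,\Gamma_Q$ we have $\PP\{\|G(w+i)-G^\sharp(w+i)\|_2>\gamma\}\le\gamma$.
\end{itemize}
The constant $C$ depends only on $I$.
\end{proposition}

\begin{proof}
Put $N=a^{-8}K$, $\ell=n^{1/1000}$ and $x_\alpha=\sqrt n\,y_\alpha$. A small constant $\kappa>0$, independent of $n$, will be chosen in Step 6. We set
\[
t=K/\kappa,\qquad\sigma=\sqrt{t/n}.
\]
We may condition on the event $\|Y\|^2\le\ell$. Then for every matrix $F$ with $n$ columns
\begin{equation}\label{frame}
\sum_\alpha|Fx_\alpha|^2\le n\ell\|F\|_2^2 .
\end{equation}
An event is called \emph{negligible} if its probability decays faster than any power of $n$. All resolvents in this proof are taken at $\Im z\ge1$. So the quantities estimated below are polynomially bounded, and negligible events do not affect the bounds on their expectations.

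We use twice the Maurey--Pisier inequality \cite{Pi}. If $F$ is a smooth function with values in a Hilbert space and $g,g'$ are independent standard Gaussian vectors, then
\begin{equation}\label{MPi}
\E\|F(g)-F(g')\|\le\frac\pi2\,\E\Big(\sum_j\|\partial_jF(g)\|^2\Big)^{1/2}.
\end{equation}

\medskip
\emph{Step 1. A Gaussian component of the weights.}
Let $f$ be the density of $\xi_1$, let $b_n=\sqrt t\,\log^{-1/4}n$, and put $f_n(x)=\inf_{|x'-x|<b_n}f(x')$. Then $\int f_n\to1$. The convolution of $f_n$ with any probability measure on $(-b_n,b_n)$ is at most $f$. Apply this to the law of $\sigma g_1/\varepsilon_n$, where $g_1$ is standard Gaussian conditioned on $|g_1|<\log^{3/4}n$. Removing this conditioning for all $m$ weights costs $o(1)$ in total variation.

So, up to such an error, we may replace $nM_n$ by
\[
H=H_0+\mathcal V(g),\qquad
\mathcal V(b)=\sigma\sum_{\alpha\in S_0}b_\alpha\,x_\alpha\otimes x_\alpha .
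\]
Here $S_0$ is a random set of indices with $\E|S_0^c|=o(n)$, and $g$ is a standard Gaussian vector of $\R^m$, independent of $(Y,H_0,S_0)$.

Let $w_0$ be uniform on $nI$ and $u_1,u_2$ uniform on $[-1/2,1/2]$, independent of each other and of the above. Put
\[
w_1=w_0+Lu_1,\qquad w=w_2=w_1+Nu_2 .
\]
Then (i) holds. Each $w_j$ is independent of $(H,H_0)$ and has density at most $1/(n|I|)$. Integrating the Poisson kernel, we get
\begin{equation}\label{av}
\E\,\eta\|G(w_j+i\eta)\|_2^2\le\pi/|I|,\qquad\eta>0,
\end{equation}
and the same for $G_0$. No object constructed below, except $w$, will depend on $u_2$.

\medskip
\emph{Step 2. The large spectral window.}
Let $\eta_1=\ell^2\sqrt n$ and
\[
S_1=\{\alpha\in S_0:\ \eta_1|G_0(w_0+i\eta_1)x_\alpha|^2\le\ell^2\}.
\]
By (\ref{frame}) and (\ref{av}), $\E|S_0\setminus S_1|\le Cn/\ell$. Consider the cube $\Omega=\{\max_\alpha|g_\alpha|\le\log n\}$, whose complement is negligible. On $\Omega$ we have $\|H-H_0\|\le\sigma n\ell\log n\le\eta_1$. The resolvent identity then gives $|G(w_0+i\eta_1)x|\le2|G_0(w_0+i\eta_1)x|$ for all $x$.

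If $|\Re z-w_0|\le\eta_1$ and $0<\Im z\le\eta_1$, then $|\lambda-w_0-i\eta_1|\le3\eta_1|\lambda-z|/\Im z$ for real $\lambda$. For such $z$ and large $n$ it follows that
\begin{equation}\label{first}
|G(z)x_\alpha|^2\le\ell^5\sqrt n\,(\Im z)^{-2},\qquad\alpha\in S_1,\quad g\in\Omega .
\end{equation}

Obtain $\tilde g$ from $g$ by resampling the coordinates in $S_1$. Put $\tilde H=H_0+\mathcal V(\tilde g)$, and let $P$ be the spectral projection of $\tilde H$ for $[w_0-L,w_0+L]$. The triple $(Y,\tilde H,w_0)$ has the same law as $(Y,H,w_0)$, and $u_1$ is independent of $(Y,H,\tilde H,w_0)$.

We have $\partial G/\partial g_\alpha=-\sigma\,Gx_\alpha(Gx_\alpha)^T$ for $\alpha\in S_0$. At $z=w_0+iL$, the bounds (\ref{MPi}), (\ref{first}), (\ref{frame}) and (\ref{av}) give
\[
\E\|G-\tilde G\|_2\le\frac\pi2\,\E\Big(\sigma^2\sum_{\alpha\in S_1}|Gx_\alpha|^4\Big)^{1/2}
\le C\sqrt t\,\ell^3n^{1/4}L^{-3/2}.
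\]
Now average over $u_1$, using Lemma \ref{l:window} with $\eta=1$. Since $L=n^{9/20}$, we obtain
\begin{equation}\label{leak}
\E\|G(w_1+i)P^\perp\|_2\le C\sqrt t\,\ell^3n^{-1/5}.
\end{equation}

\medskip
\emph{Step 3. A second selection of indices.}
Let $\mathcal F_1$ be generated by $Y$, $H_0$, $S_0$, $w_0$, $w_1$ and $\tilde g$. Given $\mathcal F_1$, the coordinates of $g$ in $S_1$ are standard Gaussian and the others are fixed. Put $\eta_2=n^{3/10}$ and $z=w_1+i\eta_2$. For an $\mathcal F_1$-measurable vector $x\ne0$ we have on $\Omega$, by (\ref{first}) and (\ref{frame}),
\[
\sum_{\beta\in S_1}\Big(\frac{\partial\log|G(z)x|}{\partial g_\beta}\Big)^2
\le\sigma^2\sum_{\beta\in S_1}\frac{|Gx_\beta|^2\,|x_\beta^TGx|^2}{|Gx|^2}
\le t\ell^6n^{-1/10}.
\]
The cube is convex, so this bounds the squared Lipschitz constant of $\log|G(z)x|$ on it. Extend the function from the cube with the same constant and apply Gaussian concentration. We obtain an $\mathcal F_1$-measurable number $\mu(x)$ such that $\mu(x)/2\le|G(z)x|\le2\mu(x)$ outside a negligible event, uniformly in $x$. Put $\mu(0)=0$, and define
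\[
S=\big\{\alpha\in S_1:\ \eta_2\big(\mu(Px_\alpha)^2+\mu(P^\perp x_\alpha)^2\big)\le\ell^2\big\}.
\]
By (\ref{frame}) and (\ref{av}), $\E|S_1\setminus S|\le Cn/\ell$. Hence $\E|S^c|=o(n)$. Moreover, $|G(w_1+i)x|\le\eta_2|G(z)x|$ for all $x$. So, outside a negligible event,
\begin{equation}\label{second}
|G(w_1+i)Px_\alpha|^2+|G(w_1+i)P^\perp x_\alpha|^2\le4\ell^2n^{3/10},\qquad\alpha\in S .
\end{equation}

Let $\mathcal F$ be generated by $\mathcal F_1$ and the $g_\alpha$, $\alpha\notin S$. Given $\mathcal F$, the vector $g_S$ is standard Gaussian. By a \emph{copy} of $H$ we mean a matrix with the same conditional law as $H$ given $\mathcal F$. Every copy satisfies (\ref{leak}), (\ref{second}), and (\ref{av}) with $j=1$.

For $b\in\R^S$ write
\[
\mathcal V_1(b)=\mathcal V(b)-P\mathcal V(b)P
=\sigma\sum_{\alpha\in S}b_\alpha\big(P^\perp x_\alpha x_\alpha^T+Px_\alpha x_\alpha^TP^\perp\big).
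\]
For two copies $H',H''$, coupled in any way, consider the Hilbert--Schmidt norm of the linear map $b\mapsto G'(z)\mathcal V_1(b)G''(z)$. Let $\Theta(H',H'')$ be its supremum over $\Im z\ge1$, $|z-w_1|\le2N$. For these $z$ we have $|G(z)x|\le(2N+2)|G(w_1+i)x|$. Thus (\ref{second}) and (\ref{frame}) give, outside a negligible event,
\[
\Theta(H',H'')^2\le CN^4t\,\ell^3n^{3/10}
\big(\|G'(w_1+i)P^\perp\|_2^2+\|G''(w_1+i)P^\perp\|_2^2\big).
\]
By (\ref{leak}) it follows that
\begin{equation}\label{Theta}
\E\,\Theta(H',H'')\le CN^2t\,\ell^5n^{-1/20}\to0 .
\end{equation}

\medskip
\emph{Step 4. Making the noise isotropic.}
Define $\mathcal L:\R^S\to\mathcal S_P$ by $P\mathcal V(b)P=\sqrt t\,\mathcal Lb$. Then
\begin{equation}\label{Lstar}
|\mathcal L^*B|^2=\frac1n\sum_{\alpha\in S}(Bx_\alpha,x_\alpha)^2,\qquad B\in\mathcal S_P .
\end{equation}
Let $\mathcal D$ be the spectral projection of $\mathcal L\mathcal L^*$ for $[0,\kappa)$. Put
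\[
\mathcal R=\sqrt\kappa\,\mathcal L^*(\mathcal L\mathcal L^*)^{-1}(1-\mathcal D),
\]
where the inverse is taken on the range of $1-\mathcal D$. These operators are $\mathcal F$-measurable, $\|\mathcal R\|\le1$, and
\begin{equation}\label{VR}
\mathcal V(\mathcal RB)=\sqrt K\,B-\sqrt K\,\mathcal DB+\mathcal V_1(\mathcal RB).
\end{equation}
After enlarging the probability space we can write
\[
g_S=g^*+\mathcal R\Gamma .
\]
Here, given $\mathcal F$, the matrix $\Gamma$ is standard Gaussian in $\mathcal S_P$, and $g^*$ is an independent centered Gaussian vector with covariance $1-\mathcal R\mathcal R^*$. We regard $H=H(\Gamma)$ as a function of $\Gamma$, with $\mathcal F$ and $g^*$ fixed.

\medskip
\emph{Step 5. The small spectral window.}
Let $\hat\Gamma$ be a conditionally independent copy of $\Gamma$, and let $\hat H=H(\hat\Gamma)$. Take $z=w_1+iN$. The map $B\mapsto GBG$ has Hilbert--Schmidt norm at most $\|G\|_2^2$. Hence (\ref{MPi}), (\ref{VR}), (\ref{av}) and (\ref{Theta}) give
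\begin{equation}\label{Ghat}
\E\|G(z)-\hat G(z)\|_2\le\frac\pi2\,\E\big(\sqrt K\|G(z)\|_2^2+\Theta(H,H)\big)
\le\frac{C\sqrt K}N+o(1).
\end{equation}
It is essential that the main term does not depend on $\kappa$.

Let $\hat Q$ be the spectral projection of $\hat H$ for $[w_1-N,w_1+N]$. By (\ref{av}), $\E\rank\hat Q\le CN$. Average over $u_2$, using Lemma \ref{l:window} and (\ref{Ghat}). For $1\le\eta\le K$ we get
\begin{equation}\label{Qleak}
\E\,\eta^{1/2}\|G(w+i\eta)\hat Q^\perp\|_2\le C\sqrt{K/N}+o(1)=Ca^4+o(1).
\end{equation}

Let $Q$ be the orthogonal projection onto $P(\ran\hat Q)$, so that $\mathcal S_Q\subset\mathcal S_P$. By (\ref{leak}),
\[
\|\hat QP^\perp\|_2\le2N\|\hat G(w_1+i)P^\perp\|_2\to0\quad\text{in probability.}
\]
When the left side is less than $1$, the ranks of $Q$ and $\hat Q$ agree and $\|Q-\hat Q\|_2^2=2\|\hat QP^\perp\|_2^2$. So $\|Q-\hat Q\|_2\to0$ in probability, and (iv) follows from (\ref{Qleak}). Property (iii) holds because $\rank Q\le\rank\hat Q$.

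\medskip
\emph{Step 6. The Gaussian block.}
The projection $Q$ is determined by $\mathcal F$, $g^*$ and $\hat\Gamma$. Given these, $\Gamma_Q=Q\Gamma Q$ is standard Gaussian in $\mathcal S_Q$ and independent of $\Gamma-\Gamma_Q$. Let $\Gamma'_Q$ be a conditionally independent copy of $\Gamma_Q$, and set
\[
\Delta=\Gamma_Q-\Gamma_Q',\qquad H'=H(\Gamma-\Delta),\qquad H_*=H'-\sqrt K\,\Gamma'_Q .
\]
Then $H'$ is a copy of $H$, property (ii) holds, and $H^\sharp=H'+\sqrt K\Delta$.

By (\ref{VR}), $H-H^\sharp=-\sqrt K\,\mathcal D\Delta+\mathcal V_1(\mathcal R\Delta)$. At $z=w+i$ two applications of the resolvent identity give
\[
G^\sharp-G=G\,(H-H^\sharp)\,G'\,(1-\sqrt K\Delta G^\sharp).
\]
Let $\chi$ be the operator norm of the restriction of $\mathcal D$ to $\mathcal S_Q$. Then
\begin{equation}\label{err}
\|G^\sharp-G\|_2\le\big(\sqrt K\chi+\Theta(H,H')\big)\|\Delta\|_2\big(1+\sqrt K\|\Delta\|_2\big).
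\end{equation}
Since $\E\rank\hat Q\le CN$, there is $D\ge1$, depending only on $N$, $\gamma$ and $I$, such that $\rank\hat Q\le D$ and $\|\Delta\|_2\le D$ with probability at least $1-\gamma/3$. Choose $\delta_0\in(0,1)$ with $\sqrt K\delta_0D(1+\sqrt KD)\le\gamma/2$. By (\ref{Theta}) and (\ref{err}), property (v) will follow from
\begin{equation}\label{chi}
\PP\{\chi>\delta_0,\ \rank\hat Q\le D\}\le\gamma/3+o(1).
\end{equation}

Put $\delta=\delta_0/(2\sqrt D)$ and $\theta=\gamma/(15N)$, and take $\zeta$ from Definition \ref{d:flex}. None of these constants depends on $\kappa$. We now fix $\kappa$ so that $\kappa n/\zeta^2\le m/20$ for large $n$.

Suppose that $\chi>\delta_0$ and $\rank\hat Q\le D$. Taking adjoints, we find $B\in\ran\mathcal D$ with $\|B\|_2=1$ and $\|QBQ\|_2>\delta_0$. Outside an event of probability $o(1)$ we then have $\|\hat QB\hat Q\|_2\ge\delta_0/2$ and $|S^c|\le m/20$. The first inequality provides a unit vector $q\in\ran\hat Q$ with $|(Bq,q)|\ge\delta$. The second, together with (\ref{Lstar}) and $|\mathcal L^*B|^2\le\kappa$, shows that $|(Bx_\alpha,x_\alpha)|>\zeta$ for at most $m/10$ indices $\alpha$. Thus $\ran\hat Q$ contains a vector which is $(\delta,\zeta)$-rigid for the matrix $\tilde H/n$ at the energy $w_0/n$.

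The set of these rigid vectors is $\mathcal F$-measurable and does not depend on $u_1$. Let $r$ be the largest size of an orthonormal system in it. Since $\hat H$ is a copy of $H$, it remains to bound the probability that the spectral subspace of $H$ for $[w_1-N,w_1+N]$ contains a rigid vector. Fix $Y$, $H$, $\tilde H$ and $w_0$. Spectral subspaces for disjoint intervals are orthogonal. So the values of $w_1$ with this property are covered by $r$ intervals of length $4N$, while $w_1$ is uniform on an interval of length $L$. By flexibility, the probability is at most
\[
\E\min(1,4Nr/L)\le4N\theta+\theta+o(1)\le\gamma/3+o(1).
\]
This proves (\ref{chi}) and the proposition.
\end{proof}

We next introduce a convenient metric. Enumerate a locally finite configuration with no point at the origin as $\dots\le x_{-2}\le x_{-1}<0<x_1\le x_2\le\cdots$. Put $1/x_j=0$ for missing points, and define
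\[
\mathsf d(x,x')=\min\Big(1,\ \sup_j|1/x_j-1/x'_j|\Big).
\]
This metrizes vague convergence on such configurations. Let $\mathcal M$ be the convex set of laws of $\Xi_\rho$, where $\rho\ge0$ is random and independent of $\Xi$. For a random configuration $x$, let $\mathsf d(x,\mathcal M)$ be the infimum of $\E\,\mathsf d(x,x')$ over all couplings in which the law of $x'$ belongs to $\mathcal M$.

\begin{proof}[Proof of Theorem \ref{t:local}]
It suffices to prove that $\mathsf d(\Xi^{(n)},\mathcal M)\to0$. Indeed, $\Xi^{(n)}$ has a point in $[-h,h]$ with probability at most $2h/|I|$. So the random intensities of the approximating processes are tight, and the theorem follows by passing to subsequences along which they converge in law.

Fix a small $a>0$, take $K$ large depending on $a$, and apply Proposition \ref{p:block} with $\gamma=K^{-2}$. We then take $n$ large. To simplify the notation, subtract $w$ from $H$, $H_*$ and $H^\sharp$. Let $\mathcal N(s)$ be the number of eigenvalues of $H$ in $[-s,s]$. By (i),
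\begin{equation}\label{Markov}
\PP\{\mathcal N(s)\ge u\}\le Cs/u+o(1).
\end{equation}

By (ii), the compression of $H_*$ to $\ran Q^\perp$ is almost surely invertible. Let $A_*$ be the corresponding Schur complement, which acts on $\ran Q$. Then
\[
QG^\sharp(0)Q=(A^\flat)^{-1},\qquad A^\flat=A_*+\sqrt K\,\Gamma_Q,
\]
and $\Gamma_Q$ is standard Gaussian given $(A_*,Q)$.

\medskip
\emph{Eigenvalues near the origin.}
Outside an event of probability $Ca$ we have $\mathcal N(a)=0$, $\|G(i)Q^\perp\|_2\le a^2$ and $\|G(i)-G^\sharp(i)\|_2\le K^{-2}$. Comparing $\|G(i)\|$ with $\|G^\sharp(i)\|$, we see that $H^\sharp$ has no eigenvalue in $[-a/2,a/2]$. The identity
\[
G(0)-G^\sharp(0)=(1-iG(0))\big(G(i)-G^\sharp(i)\big)(1-iG^\sharp(0))
\]
then gives $\|G(0)-G^\sharp(0)\|_2\le Ca^{-2}K^{-2}$. We also have $\|G(0)Q^\perp\|_2\le2a$. Therefore $\|G(0)-QG^\sharp(0)Q\|\le Ca$, and Weyl's inequality yields
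\begin{equation}\label{close}
\E\,\mathsf d(\spec H,\spec A^\flat)\le Ca .
\end{equation}

\medskip
\emph{A lower bound for the density of $A^\flat$.}
Let $\eta=K^{99/100}$ and $\eta'=a^2\eta$. Let $G_>$ be the part of $G(0)$ which corresponds to the eigenvalues of $H$ outside $[-\eta',\eta']$. By (iv) and (\ref{Markov}), outside a further event of probability $Ca$,
\[
\|G_>Q^\perp\|_2^2\le2\|G(i\eta')Q^\perp\|_2^2\le2a^2/\eta,\qquad\mathcal N(\eta')\le a\eta/8 .
\]
So $QG^\sharp(0)Q$ is the sum of three matrices: $G_>$, a matrix of rank at most $\mathcal N(\eta')$, and a matrix of squared Hilbert--Schmidt norm at most $Ca^2/\eta$. The first has $\mathcal N(\eta)-\mathcal N(\eta')$ singular values not less than $1/\eta$. The third has at most $Ca^2\eta$ singular values above $1/(2\eta)$. It follows that $A^\flat$ has at least $\mathcal N(\eta)-2\mathcal N(\eta')-Ca^2\eta$ eigenvalues in $[-2\eta,2\eta]$.

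Let $\mathcal C$ be the event that $A^\flat$ has at least $a\eta/2$ eigenvalues in $[-2\eta,2\eta]$. Since $a$ is small, we have shown that $\PP\{\mathcal N(\eta)\ge a\eta,\ \mathcal C^c\}\le Ca$. Put $d=\rank Q$ and
\[
\mathcal A=\big\{d\le a^{-9}K,\ \PP\{\mathcal C\mid A_*,Q\}\ge a\big\}.
\]
Using also (iii), we get
\begin{equation}\label{Ac}
\PP\{\mathcal A^c,\ \mathcal N(\eta)\ge a\eta\}\le Ca .
\end{equation}

\medskip
\emph{On the event $\mathcal A$.}
Here $a\eta/2\le d\le a^{-9}K$. Given $(A_*,Q)$ we can write $A^\flat=\sqrt{Kd/2}\,(A_d+W_d)$ with $A_d$ non-random. The number $h=2\eta/\sqrt{Kd/2}$ satisfies
\[
d^{-1/50}\le h\le C(a)K^{-1/200},\qquad dh\le C(a)\eta .
\]
So Lemma \ref{l:goe} applies as $K\to\infty$, uniformly on $\mathcal A$. Passing from $d(A_d+W_d)$ to $A^\flat$ multiplies the reciprocals of the eigenvalues by $\sqrt{2d/K}\le C(a)$. Hence, on $\mathcal A$, the conditional law of $\spec A^\flat$ is within distance $a$ of $\mathcal M$ when $K$ is large.

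\medskip
\emph{On the event $\mathcal A^c$.}
We claim that
\begin{equation}\label{empty}
\PP\{\mathcal N(\eta)<a\eta,\ \mathcal N(a^{-1/2})\ge1\}\le Ca^{1/2}+o(1).
\end{equation}
By (i) we may check this for $nM_n$ and a uniform point $w$ of $nI$. Cover $nI$ by consecutive intervals of length $\eta/2$. Suppose that one of them contains a point $w$ with $\mathcal N(\eta)<a\eta$. Then its $a^{-1/2}$-neighbourhood contains fewer than $a\eta$ eigenvalues. So the points of this interval which lie within $a^{-1/2}$ of the spectrum have measure at most $2a^{1/2}\eta$. This proves (\ref{empty}).

By (\ref{Ac}) and (\ref{empty}), $\E\{1_{\mathcal A^c}\mathsf d(\spec H,\emptyset)\}\le Ca^{1/2}+o(1)$. We therefore take $\rho=0$ on $\mathcal A^c$. Together with (\ref{close}) and (i) this gives
\[
\limsup_{n\to\infty}\mathsf d(\Xi^{(n)},\mathcal M)\le Ca^{1/2}.
\]
Since $a$ is arbitrary, the theorem follows.
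\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
We first show that eigenvalues do not cluster, by the method of Combes, Germinet and Klein \cite{CGK}. Let $J$ be an interval in a small fixed neighbourhood of $I$, and let $\nu(J)$ be the number of eigenvalues of $M_n$ in $J$. Then
\[
\nu(J)\le C\sum_\alpha(1_J(M_n)y_\alpha,y_\alpha).
\]
In case (II) the sum equals $\nu(J)$. In case (I) the bound follows from $\Tr M_n1_J(M_n)=\sum_\alpha\tau_\alpha(1_J(M_n)y_\alpha,y_\alpha)$.

By spectral averaging \cite{SW}, the integral of the $\alpha$-th term over $\tau_\alpha\in\R$ is at most $|J|$. The density of $\tau_\alpha$ is bounded, since $\varepsilon$ is fixed. Let $\nu^\alpha(J)$ be the count with $\tau_\alpha$ replaced by $0$. It is independent of $\tau_\alpha$, and $|\nu-\nu^\alpha|\le1$ by interlacing. Therefore $\E\nu(J)\le Cn|J|$ and
\begin{equation}\label{Minami}
\E\nu(J)^2\le C|J|\sum_\alpha\E\{\nu^\alpha(J)+1\}\le Cn|J|(1+n|J|).
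\end{equation}

For an ordered configuration $x$, let $\varphi^\circ_i$ be the value of $\varphi-\langle\varphi\rangle_{\rm GOE}$ at the $k$ gaps following $x_i$, and zero if there are fewer than $k$ such gaps. Put
\[
\Psi_s(x)=\frac1s\sum_{i:\ 0<x_i,\ x_{i+k}<s}\varphi^\circ_i .
\]
Let $x=\spec(nM_n)$ and integrate $\Psi_s(x-w)$ over $w\in nI$. If $x_i\in nI$ is farther than $s$ from the endpoints of $nI$, then $\varphi_i^\circ$ receives the weight $1-\min(1,(x_{i+k}-x_i)/s)$. The sum of these minima is at most $k+kn|I|/s$. Points farther than $s$ from $nI$ receive no weight. The expected number of points within $s$ of the endpoints is $O(s)$. Hence
\begin{equation}\label{Psi}
\E\Big|\frac1n\sum_{\lambda_i\in I}\varphi^\circ_i\Big|\le|I|\,\E|\Psi_s(\Xi^{(n)})|+\frac Cs+o(1).
\end{equation}

By Lemma \ref{l:flex} and Theorem \ref{t:local}, every subsequence has a further subsequence along which $\Xi^{(n)}$ converges in law to some $\Xi_\rho$. By Fatou's lemma $\E\rho<\infty$. The functional $\Psi_s$ is almost surely continuous at $\Xi_\rho$, and $\Psi_s(\Xi^{(n)})$ is uniformly integrable by (\ref{Minami}). So along the subsequence
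\[
\E|\Psi_s(\Xi^{(n)})|\to\E|\Psi_s(\Xi_\rho)|=\E\{1_{\rho>0}\,\rho\,|\Psi_{\rho s}(\Xi)|\}.
\]
The function $s\mapsto\E|\Psi_s(\Xi)|$ is bounded, and it tends to zero at infinity by the ergodic theorem. By dominated convergence the right side tends to zero as $s\to\infty$. Thus the left side of (\ref{Psi}) tends to zero for every $I$. Now (\ref{main}) follows from Lemma \ref{l:tight}, and the last assertion of the theorem from Lemma \ref{l:lc}.
\end{proof}

\section{Auxiliary results}\label{s:aux}

\begin{lemma}\label{l:ball}
For all $\delta,\Lambda>0$ there is $\zeta>0$ with the following property. For every $r\ge1$, every $\delta$-admissible tuple $B_1,\dots,B_r$ in any dimension, and a standard Gaussian vector $v$,
\[
\PP\{\max_l|(B_lv,v)|\le\zeta\}\le e^{-\Lambda r}.
\]
\end{lemma}

\begin{proof}
We start with a linear version. Let $F$ be a matrix with $r$ rows such that $\|F\|_1\ge\beta r$ and $\|F\|_2^2\le Dr$. We claim that for every $\Lambda'$ there is $\zeta=\zeta(\beta,D,\Lambda')>0$ such that, for all $b\in\R^r$,
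\begin{equation}\label{lin}
\PP\Big\{\sum_l|(Fv+b)_l|\le\zeta r\Big\}\le e^{-\Lambda'r}.
\end{equation}
On this event at most $\sqrt\zeta\,r$ coordinates exceed $\sqrt\zeta$ in modulus. There are at most $2^r$ possible sets of such coordinates. Fix one, and delete the corresponding rows to obtain $F'$ and $b'$. For small $\zeta$,
\[
\|F'\|_1\ge\beta r-\zeta^{1/4}D^{1/2}r\ge\beta r/2 .
\]
By the Schwarz inequality, $F'$ has at least $\beta^2r/(16D)$ singular values not less than $\beta/4$. Hence
\[
\PP\{|F'v+b'|^2\le\zeta r\}\le e^{r/2}\,\E e^{-|F'v+b'|^2/(2\zeta)}
\le e^{r/2}\Big(1+\frac{\beta^2}{16\zeta}\Big)^{-\beta^2r/(32D)},
\]
and (\ref{lin}) follows.

Let $\Sigma=\sum_lB_l^2$, so that $\Tr\Sigma\le r$. Let $\Pi$ be the spectral projection of $\Sigma$ for $[0,4/\delta^2]$. Then $\rank\Pi^\perp\le\delta^2r/4$. We use the standard decoupling of quadratic forms (see, e.g., \cite{CTV}). Obtain $v'$ from $v$ by resampling $\Pi v$. The pair $(v-v',v+v')$ has the law of $\sqrt2\,(\Pi g,\,g'+\Pi^\perp g'')$, where $g,g',g''$ are independent standard Gaussian vectors. Let $\pi_0$ be the probability in the lemma. Conditioning on $\Pi^\perp v$ and using the Schwarz inequality, we get
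\begin{equation}\label{dec}
\pi_0^2\le\PP\{\max_l|(B_l\Pi g,\,g'+\Pi^\perp g'')|\le\zeta\}.
\end{equation}

Let $F(g)$ be the matrix with rows $B_l\Pi g$. Then $\|F(g)\|_2^2=(\Pi\Sigma\Pi g,g)$, and so $\E\exp(\delta^2\|F(g)\|_2^2/16)\le e^{\delta^2r/8}$. Thus $\|F(g)\|_2^2\le Dr$ with probability at least $1-e^{-\Lambda'r}$, for some $D=D(\delta,\Lambda')$.

By (\ref{adm}), any matrix with rows $\pm q_l$ has operator norm at most $1$. By duality,
\[
\|F(g)\|_1\ge\sum_l|(B_l\Pi g,q_l)|=\sum_l|(F_0\Pi g)_l|,
\]
where $F_0$ has rows $B_lq_l$. For the same reason $\|F_0\|_1\ge\delta r$. Since $\|F_0\|_2^2\le r$, we have $\|F_0\Pi^\perp\|_1\le\delta r/2$, and so $\|F_0\Pi\|_1\ge\delta r/2$. Apply (\ref{lin}) to $F_0\Pi$. It gives $\|F(g)\|_1\ge\beta r$ with probability at least $1-e^{-\Lambda'r}$, for some $\beta=\beta(\delta,\Lambda')>0$.

Finally, condition on $g$ and $g''$ in (\ref{dec}) and apply (\ref{lin}) to $F(g)$. For small $\zeta$ we obtain $\pi_0^2\le3e^{-\Lambda'r}$. Take $\Lambda'=2\Lambda+2$.
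\end{proof}

\begin{lemma}\label{l:window}
Let $H,H'$ be real symmetric matrices, and let $P$ be the spectral projection of $H'$ for $[w-R,w+R]$. Then for $\eta>0$ and $z=w+iR$,
\[
\int_{-1/2}^{1/2}\eta\|G(w+Ru+i\eta)P^\perp\|_2^2\,du
\le CR\|G(z)-G'(z)\|_2^2+C\eta\|G(z)\|_2^2,
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Take $w=0$, and let $(\lambda_j,\psi_j)$ and $(\lambda'_l,\psi'_l)$ be the eigenpairs of $H$ and $H'$. The left side equals $\sum_j\omega(\lambda_j)|P^\perp\psi_j|^2$, where
\[
\omega(\lambda)=\int_{-1/2}^{1/2}\frac{\eta\,du}{(\lambda-Ru)^2+\eta^2}\le\frac\pi R .
\]
For $|\lambda|>3R/4$ we have $\omega(\lambda)\le C\eta/(\lambda^2+R^2)$. These eigenvalues give the second term of the bound.

If $|\lambda|\le3R/4$ and $|\lambda'|>R$, then $|(\lambda-z)^{-1}-(\lambda'-z)^{-1}|\ge1/(8R)$. Since
\[
\|G(z)-G'(z)\|_2^2=\sum_{j,l}\big|(\lambda_j-z)^{-1}-(\lambda'_l-z)^{-1}\big|^2(\psi_j,\psi'_l)^2,
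\]
we get $\sum_{|\lambda_j|\le3R/4}|P^\perp\psi_j|^2\le64R^2\|G(z)-G'(z)\|_2^2$. This gives the first term.
\end{proof}

For the last lemma we need two published results. For a symmetric $d\times d$ matrix $V$ put $m_V(z)=d^{-1}\Tr(V-z)^{-1}$. For $s>0$ and $\Im z>0$, the equation
\[
f(z)=m_V(z+sf(z))
\]
has a unique solution $f=f_{V,s}$ with positive imaginary part. By Biane \cite{Bi}, $|f_{V,s}|\le s^{-1/2}$, and $f_{V,s}$ is the Stieltjes transform of a probability density $\varrho_{V,s}$. This density is H\"older continuous of order $1/3$, uniformly in $V$ and $s\in[1/2,1]$.

The second result is \cite[Theorem 2.2]{LSY}, which we state for a particular choice of parameters. Let $V$ be non-random with $\|V\|\le d^3$, and suppose that for some constants $c_1,C_1>0$
\begin{equation}\label{reg}
c_1\le\Im m_V(z)\le C_1\quad\text{for}\quad|\Re z|\le d^{-1/50},\quad d^{-1/15}\le\Im z\le10 .
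\end{equation}
Let $s=d^{-1/20}$. Then all correlation functions of $\spec\big(d\varrho_{V,s}(0)(V+\sqrt s\,W_d)\big)$, integrated against smooth compactly supported test functions, converge to those of $\Xi$. By the method of moments, these point processes converge in law to $\Xi$.

Under (\ref{reg}) we also have $c_1\le\pi\varrho_{V,s}(0)\le C_1$. Indeed, let $\eta$ decrease from $1$ to $0$. The point $i\eta+sf_{V,s}(i\eta)$ stays within $\sqrt s$ of $i\eta$. As long as it is in the domain of (\ref{reg}), its imaginary part is at least $c_1s>2d^{-1/15}$. By continuity it never leaves this domain.

\begin{lemma}\label{l:goe}
Let $b>0$, let $A_d$ be arbitrary non-random symmetric $d\times d$ matrices, and let $d^{-1/50}\le h=h_d\to0$. Suppose that, with probability at least $b$, the matrix $A_d+W_d$ has at least $bdh$ eigenvalues in $[-h,h]$. Then
\[
\mathsf d\big(\spec(d(A_d+W_d)),\mathcal M\big)\to0,\qquad d\to\infty .
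\]
\end{lemma}

\begin{proof}
Assume first that $\|A_d\|\le d^2$. Let $s=d^{-1/20}$ and $v=1-s$. Write
\[
A_d+W_d=V+\sqrt s\,W'',\qquad V=A_d+\sqrt v\,W',
\]
where $W',W''$ are independent copies of $W_d$. Put $f=f_{A_d,v}$. We check (\ref{reg}) for $V$ by a standard argument (cf.\ \cite[Chapter 2]{PS}).

Let $d^{-1/15}\le\eta=\Im z\le10$, $G=(V-z)^{-1}$, $\bar m=\E m_V(z)$ and $\omega=z+v\bar m$. The Gaussian Poincar\'e inequality gives $\mathbf{Var}\{m_V(z)\}\le Cd^{-2}\eta^{-4}$. Gaussian integration by parts gives
\[
(A_d-\omega)\,\E G=1+v\,\E\{(m_V-\bar m)G+d^{-1}G^2\}.
\]
Hence $\bar m=m_{A_d}(\omega)+\epsilon$ with $|\epsilon|\le Cd^{-1}\eta^{-4}$. By uniqueness, $m_{A_d}(\omega)=f(z+v\epsilon)$, and so $|\bar m-f(z)|\le Cd^{-1}\eta^{-6}=o(1)$. Both $m_V$ and $f$ have derivatives bounded by $\eta^{-2}$. Chebyshev's inequality on a net of mesh $d^{-1/5}$ now shows that $m_V-f\to0$ in probability, uniformly for $|\Re z|\le1$ and $d^{-1/15}\le\Im z\le10$.

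We have $\sqrt s\,\|W''\|\le h$ with probability tending to one. So, with probability at least $b/2$, the matrix $V$ has at least $bdh$ eigenvalues in $[-2h,2h]$. On this event $\Im m_V(2ih)\ge b/4$. Since $f$ is non-random, $\Im f(2ih)\ge b/5$ for large $d$. By the H\"older bound and $h\to0$, the density $\varrho_{A_d,v}$ is bounded below on a neighbourhood of $0$, with both the bound and the neighbourhood depending only on $b$. The Poisson formula then bounds $\Im f$ below on the domain of (\ref{reg}). Also $|f|\le2$.

Thus (\ref{reg}) and $\|V\|\le d^3$ hold with probability tending to one. Conditioning on $V$ and applying \cite{LSY}, we obtain the assertion, with bounded intensities $\rho=\varrho_{V,s}(0)$.

For general $A_d$, replace its eigenvalues of modulus greater than $d^2$ by $d^2$. Split $\R^d$ into the span of their eigenvectors and its orthogonal complement $U$. Let $\|W_d\|\le3$ and $|x|\le1$. For both the old and the new $A_d$, the Schur complement of $A_d+W_d-x$ on $U$ differs by $O(d^{-2})$ from the compression of this matrix to $U$. The two compressions coincide. By additivity of inertia, the replacement moves the eigenvalues in $[-1/2,1/2]$ by $O(d^{-2})$. So the new matrix satisfies the hypothesis with $b/2$ and $2h$, and the conclusion for it implies the conclusion for the old one.
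\end{proof}

\end{document}
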